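\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Sim}{\mathcal{S}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bft}{\mathbf{t}}
\newcommand{\bfX}{\mathbf{X}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
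\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\All}{All}
\DeclareMathOperator{\Nil}{Nil}

\begin{document}

\title[Functional equations for representation zeta functions]{Representation zeta functions of $\SL_n(\oo)$ and its parahoric subgroups and their functional equations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Avni, Klopsch, Onn and Voll proved functional equations for the representation zeta functions of principal congruence subgroups. They asked whether anything similar holds for the full compact groups, whose zeta functions are the Euler factors of arithmetic groups. We answer this for $\SL_n$, for every $n$ and almost all primes. Inverting the residue cardinality turns the zeta function of $\SL_n(\oo)$ into an alternating sum of the zeta functions of its parahoric subgroups. The Igusa-type function built from all these zeta functions satisfies a functional equation, and so does the zeta function of the Iwahori subgroup.

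We prove a refinement for finite congruence quotients, which covers their class numbers. The proof compares irreducible characters with solutions of moment map equations for quivers over finite local rings.
\end{abstract}

\maketitle

\section{Introduction and discussion of results}

\subsection{General introduction}
Local zeta functions of algebraic origin often change only by a monomial factor when the residue cardinality $q$ is replaced by $q^{-1}$. Denef and Meuser \cite{DM} proved this for Igusa's zeta functions of homogeneous polynomials, and Voll \cite{Vo} proved it for zeta functions of rings and nilpotent groups. Avni, Klopsch, Onn and Voll \cite[Theorem~A]{AKOV1} obtained such equations for the \emph{representation zeta functions}
\[
\zeta_G(s)=\sum_{\chi\in\Irr(G)}\chi(1)^{-s}
\]
of principal congruence subgroups $G$ of semisimple $p$-adic groups. Here $\Irr(G)$ is the set of continuous irreducible complex characters.

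The last result concerns pro-$p$ groups. The Euler factors of an arithmetic group, however, come from the full compact groups. For $n\ge3$, for instance, $\zeta_{\SL_n(\Z)}=\zeta_{\SL_n(\C)}\prod_p\zeta_{\SL_n(\Z_p)}$. In \cite[Section~1.3]{AKOV1} it is asked whether the generic Euler factors satisfy functional equations. The authors add that even for $\SL_2$ and $\SL_3$, where the factors are known explicitly \cite{Ja,AKOV2}, it is unclear what inversion of the prime should mean.

We settle this question for $\SL_n$ and all $n$. The shape of the answer goes back to the work of Klopsch and Voll \cite{KV} on finite formed spaces. The symmetry found there belongs to a whole family of polynomials, indexed by the types of flags, and it is expressed as a functional equation for an \emph{Igusa-type function} encoding the family. We show that $\zeta_{\SL_n(\oo)}$ is one member of a family with the same kind of symmetry. The other members come from the stabilisers of flags over the residue field.

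\subsection{Detailed statement of results}
\subsubsection{Inversion of the prime}
Throughout, $q=p^f$ is a prime power, $\oo$ is the unramified extension of $\Z_p$ with residue field $\F_q$, and $\oo_m=\oo/p^m\oo$. Almost all completions of a ring of algebraic integers have this form.

Consider the functions $c$ on prime powers such that, for each $p$, there is a finite expression $c(p^f)=\sum_i a_i\beta_i^{f}$ with $a_i,\beta_i\in\C^\times$. Point counts of varieties are examples. Put $c^*(p^f)=\sum_i a_i\beta_i^{-f}$. We identify functions which agree for almost all $p$, and we invert the non-zero polynomials in $q$. This gives a ring $\KK\supseteq\Q(q)$ with an involution $*$, and $q^*=q^{-1}$.

Call a family of Dirichlet series, indexed by $q$, \emph{admissible} if for almost all $p$ it is given by a finite sum
\begin{equation}\label{eq:adm}
Z(s)=\sum_g g(q)^{-s}\,W_g(q^{-s}).
\end{equation}
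Here each $g$ is a positive rational multiple of a product of integral powers of cyclotomic polynomials, and each $W_g$ is a polynomial over $\KK$ divided by a non-zero polynomial over $\Q(q)$. The $W_g$ may involve further indeterminates. For large $p$ the numbers $g(q)$ are distinct and prime to $p$, so $Z$ determines the $W_g$. We define
\[
Z^*(s)=\sum_g|g(q^{-1})|^{-s}\,W_g^*(q^{-s}),
\]
where $W_g^*$ arises by applying $*$ to the coefficients and inverting all indeterminates. Note that $|g(q^{-1})|=q^{-\deg g}g(q)$. If only $g=1$ occurs, this is the operation used in \cite{DM,Vo,AKOV1}.

\subsubsection{Theorem A}
Fix $n\ge2$. For $J\subseteq[n-1]$ let $P_J\le\SL_n(\oo)$ be the stabiliser of a flag in $\F_q^n$ whose proper non-zero members have the dimensions $j\in J$. Thus $P_\varnothing=\SL_n(\oo)$, and $P_{[n-1]}$ is the Iwahori subgroup. Put
\[
\alpha^J(s)=|\SL_n(\oo):P_J|^{-s}\,\zeta_{P_J}(s).
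\]
Following \cite{KV}, let $(F_J(\bfX))_{J\subseteq[n-1]}$ be rational functions over $\Q$ with the \emph{inversion property}
\begin{equation}\tag{IP}\label{eq:IP}
F_J(\bfX^{-1})=(-1)^{|J|}\sum_{K\subseteq J}F_K(\bfX)\qquad\text{for all }J,
\end{equation}
such as $F_J=\prod_{j\in J}X_j/(1-X_j)$. The associated Igusa-type function is
\[
\Ig_n(s,\bfX)=\sum_{J\subseteq[n-1]}\alpha^J(s)F_J(\bfX).
\]

\begin{thmx}\label{thm:A}
For every $n\ge2$ and $J\subseteq[n-1]$ the family $\alpha^J$ is admissible, and
\begin{equation}\label{eq:A}
(\alpha^J)^*=q^{\binom n2s}\sum_{J\subseteq I\subseteq[n-1]}(-1)^{|I|}\alpha^I .
\end{equation}
Consequently the Igusa-type function satisfies the functional equation
\[
\Ig_n^*=q^{\binom n2s}\,\Ig_n .
\]
\end{thmx}

The two extreme choices of $J$ give the following.

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(i)] The Iwahori subgroup $P=P_{[n-1]}$ satisfies $\zeta_P^*=(-1)^{n-1}\zeta_P$.
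\item[(ii)] We have $\zeta_{\SL_n(\oo)}^*=q^{\binom n2s}\sum_I(-1)^{|I|}\alpha^I$. This is not of the form $\pm q^{a+bs}\zeta_{\SL_n(\oo)}$.
\end{enumerate}
\end{corollary}

So the Euler factor is not reproduced by inversion alone. Inversion has to be combined with the alternating sum over parabolic subgroups familiar from Alvis--Curtis duality.

\subsubsection{Theorem B}
We deduce Theorem~\ref{thm:A} from a statement about finite groups. Let $P_{J,m}$ be the image of $P_J$ in $\SL_n(\oo_m)$, and put
\[
\mathcal Z^J(s,T)=|\SL_n(\oo):P_J|^{-s}\sum_{m\ge1}\zeta_{P_{J,m}}(s)\,T^m .
\]

\begin{thmx}\label{thm:B}
For every $n\ge 2$ and $J\subseteq[n-1]$ the family $\mathcal Z^J$ is admissible. Its denominators may be taken to be products of factors $1-q^{a+bs}T^c$ with $c\ge1$, and
\[
(\mathcal Z^J)^*=-T^{-1}q^{\binom n2s}\sum_{J\subseteq I\subseteq[n-1]}(-1)^{|I|}\mathcal Z^I .
\]
\end{thmx}

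At $s=0$ this concerns the numbers of conjugacy classes of the groups $P_{J,m}$. For $J=\varnothing$ their generating function was studied in \cite{BDOP}.

We outline the proof. Clifford theory and the orbit method express $\mathcal Z^J$ in terms of two ingredients. One consists of the character degrees of finite general linear groups. They are symmetric under conjugation of partitions, a symmetry exploited for character varieties in \cite{HRV}. The other is a family of series $Y$ which count certain simple objects. We cannot classify these objects, but we prove a reciprocity law for the series $Y$ (Theorem~\ref{thm:Y}). To do so we show that the same series govern the numbers of solutions of moment map equations over $\oo_m$. Those numbers are accessible through Denef's formula and a torus action.

\begin{remark}[Sources and scope]
The reduction of functionals in Section~\ref{sec:cells} is in the spirit of Duflo's Mackey theory \cite{Du}. It iterates the passage to the shadows used in \cite{AKOV2}; see \cite{CMO} for another inductive approach to $\Irr(\GL_n(\oo_m))$. Lemma~\ref{lem:count} adapts the argument of \cite{DM}. Lemma~\ref{lem:res} is a twisted variant of results of Bozec, Schiffmann and Vasserot \cite{BSV}; see also \cite{Da}. Its proof follows theirs, and uses ideas from \cite{Ha} and from Nakajima's appendix to \cite{CBV}. We do not treat outer forms, other root systems or the global part of the question in \cite{AKOV1}.
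\end{remark}

\subsection{Organisation and notation}
Section~\ref{sec:geom} contains the geometric input. In Section~\ref{sec:cells} we define the series $Y$ and state their reciprocity law. We deduce the main results from it in Section~\ref{sec:char} and prove it in Section~\ref{sec:quiver}. The Appendix treats $n=2$ and $n=3$.

We write $[a]=\{1,\dots,a\}$, and $|v|$ for the sum of the entries of a vector $v$. The M\"obius function is $\mu$, and $[z^a]W$ is the coefficient of $z^a$ in $W$. For a finite $\oo_m$-module $V$ put $V^\vee=\Hom_\oo(V,\oo_m)$. We fix a primitive additive character $\psi$ of $\oo_m$, so that $\lambda\mapsto\psi\lambda$ identifies $V^\vee$ with the character group of $V$. The prime $p$ is always large compared with the ranks involved.

\section{Rational functions from varieties}\label{sec:geom}

Let $\bft$ be a finite family of indeterminates. An \emph{admissible series} is an element of $\KK[\bft^{\pm1},T^{\pm1}]$ divided by a product of factors $1-q^a\bft^bT^c$ with $c\ge1$. We identify it with its expansion in $T$, and put
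\[
W^\dagger=-T\,W^* .
\]
For $u\in\KK[\bft^{\pm1}]$ and a monomial $x$ in $q$ and $\bft$ we have
\begin{equation}\label{eq:rules}
(uW)^\dagger=u^*W^\dagger,\qquad \bigl(W(xT)\bigr)^\dagger=x^{-1}W^\dagger(xT).
\end{equation}
Substituting monomials for the variables $\bft$ commutes with $\dagger$. An admissible series which vanishes whenever non-negative powers of $q$ are substituted for the variables $\bft$ is zero. Indeed, finitely many substitutions determine its numerator, since the relevant Vandermonde determinants are units of $\KK$.

Let $\sigma$ be an automorphism of finite order of a quasi-projective scheme $Z$. We write $Z_\sigma$ for the corresponding twist over $\F_q$ or $\oo$. Its points are the points over unramified extensions on which Frobenius acts as $\sigma$.

\begin{lemma}\label{lem:BB}
Let $Z$ be a smooth variety of pure dimension $d$ over $\F_p$ with commuting actions of $\Gm$ and $\sigma$. Let $\pi\colon Z\to V^+\oplus V^-$ be a projective $\Gm$-equivariant morphism to a representation with positive weights on $V^+$ and negative weights on $V^-$. Then $Z^\pm=\pi^{-1}(V^\pm)$ are $\sigma$-stable, and
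\[
|Z^+_\sigma(\F_q)|^*=q^{-d}\,|Z^-_{\sigma^{-1}}(\F_q)| .
\]
\end{lemma}

\begin{proof}
By properness, $Z^+$ and $Z^-$ consist of the points whose orbits have a limit at $0$ and at $\infty$, respectively. The fixed locus lies in $\pi^{-1}(0)$ and is smooth and projective. Let $F$ be its open and closed part where the tangent space has $a$ positive and $b$ negative weights. The Bia{\l}ynicki-Birula decomposition \cite{BB,He} shows that $F$ contributes $q^a|F_\sigma(\F_q)|$ points to $Z^+_\sigma$ and $q^b|F_{\sigma^{-1}}(\F_q)|$ points to $Z^-_{\sigma^{-1}}$. The trace formula and Poincar\'e duality give $|F_\sigma(\F_q)|^*=q^{a+b-d}|F_{\sigma^{-1}}(\F_q)|$.
\end{proof}

We recall Denef's formula \cite{De}, in the form for several ideals \cite{VZ,Vo}. Let $\sigma$ permute the coordinates of $V=\mathbb A^d_\Z$, and let $\mathfrak a_1,\dots,\mathfrak a_r$ be non-zero $\sigma$-stable ideals. Let $\pi\colon Z\to V$ be a functorial principalisation of their product over $\Q$; see \cite[Chapter~3]{Ko}. Algebraic group actions preserving the ideals lift to $Z$. There are smooth $\sigma$-stable divisors $D_\kappa$ with normal crossings such that $\mathfrak a_i$ and the Jacobian of $\pi$ define the divisors $\sum N_{\kappa i}D_\kappa$ and $\sum(\nu_\kappa-1)D_\kappa$. For almost all $p$ these data and their twists have good reduction. Let $\Sigma\subseteq V$ be a $\sigma$-stable coordinate subspace. Integrating over the points of $V_\sigma(\oo)$ which reduce into $\Sigma$ gives
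\begin{equation}\label{eq:Denef}
\int\prod_i x_i^{\ord\mathfrak a_i}
=q^{-d}\sum_{K}\bigl|(D_K\cap\pi^{-1}\Sigma)_\sigma(\F_q)\bigr|\prod_{\kappa\in K}\frac{qu_\kappa-1}{1-u_\kappa}.
\end{equation}
Here $K$ runs over all sets of indices, $D_K=\bigcap_{\kappa\in K}D_\kappa$, and $u_\kappa=q^{-\nu_\kappa}\prod_ix_i^{N_{\kappa i}}$.

\begin{lemma}\label{lem:count}
Let $\Gm$ act diagonally on $V=V^+\oplus V^-$ as in Lemma~\ref{lem:BB}, commuting with $\sigma$. Let $\mathfrak a$ be an ideal stable under both actions. Let $n^\pm_{\sigma,m}$ be the number of zeros of $\mathfrak a$ in $V_\sigma(\oo_m)$ which reduce into $V^\pm$. Then the following series are admissible, and
\[
\Bigl(\sum_{m\ge1}n^+_{\sigma,m}T^m\Bigr)^\dagger=\sum_{m\ge1}n^-_{\sigma^{-1},m}T^m .
\]
\end{lemma}

\begin{proof}
Let $I^\pm(T)$ be the integral of $1-T^{\ord\mathfrak a}$ over the points of $V_{\sigma^{\pm1}}(\oo)$ which reduce into $V^\pm$, with $T^\infty=0$. The two series are $\Phi^\pm(q^dT)$, where $\Phi^\pm=TI^\pm/(1-T)$. The operation $*$ multiplies each factor $(qu_\kappa-1)/(1-u_\kappa)$ in \eqref{eq:Denef} by $q^{-1}$. Apply Lemma~\ref{lem:BB} to $V$ and, if $\mathfrak a\neq0$, to the varieties $D_K$, which have dimension $d-|K|$. We obtain $(I^+)^*=q^dI^-$. Hence $(\Phi^+)^\dagger=q^d\Phi^-$, and \eqref{eq:rules} gives the claim.
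\end{proof}

\section{Functionals on finite algebras}\label{sec:cells}

\subsection{Cells}
Let $A$ be a finite $\oo_m$-algebra and $\lambda\in A^\vee$. For a submodule $V\subseteq A$ put $V^\perp=\{a\in A\mid\lambda([a,V])=0\}$. Define
\[
A_0=A,\qquad N_i=\rad A_i,\qquad A_{i+1}=N_i+(A_i\cap N_i^\perp).
\]
For $a,b\in A_i\cap N_i^\perp$ and $x\in N_i$ we have $\lambda(abx)=\lambda(bxa)=\lambda(xab)$. So $A_i\cap N_i^\perp$ and $A_{i+1}$ are subalgebras. The $A_i$ decrease and the $N_i$ increase. Denote their final values by $B$ and $N$, and put
\[
S=N^\perp,\qquad N^0=N\cap S,\qquad \Lambda=B/N .
\]
The \emph{cell} of $\lambda$ is the set of functionals on $A$ which agree with $\lambda$ on $N$.

\begin{lemma}\label{lem:cells}
\begin{enumerate}
\item[(i)] $S$ is a subalgebra of $B$, and $B=N+S$. Thus $\Lambda=S/N^0$ and $N^0=\rad S$.
\item[(ii)] All members of a cell have the same $A_i$, $N_i$ and $S$. The cells partition $A^\vee$, and the stabiliser of a cell in $A^\times$ is $S^\times$.
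\item[(iii)] $\lambda$ vanishes on $[S,S]\cap N$.
\item[(iv)] If $\eta\in S$ is idempotent, then the data attached to $\lambda|_{\eta A\eta}$ are $\eta B\eta$, $\eta N\eta$ and $\eta S\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $N_i\subseteq N$, induction gives $S\subseteq A_i$ for all $i$. So $S=B\cap N^\perp$.

(ii) The algebra $A_i\cap N_i^\perp$ depends only on $\lambda|_{N_i}$, which gives the first two assertions. Its unit group is the stabiliser of $\lambda|_{N_i}$ in $A_i^\times$. A unit stabilising the cell normalises each $N_i$ and fixes $\lambda|_{N_i}$. By induction it lies in every $A_i$, and hence in $S$. Conversely, $S^\times$ normalises $N$ and fixes $\lambda|_N$.

(iii) The form $\beta(x,y)=\lambda([x,y])$ on $S$ descends to $\Lambda$ and satisfies $\beta(xy,z)=\beta(x,yz)+\beta(y,zx)$. It is therefore a derivation $\Lambda\to\Lambda^\vee$. As $\Lambda$ is separable over $\F_q$, this derivation is inner. So there is $\nu\in\Lambda^\vee$ which agrees with $\lambda$ on $[S,S]$.

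(iv) The functional $\lambda$ vanishes on $\eta N_i(1-\eta)$ and $(1-\eta)N_i\eta$. Hence $\lambda([a,x])=\lambda([a,\eta x\eta])$ for $a\in\eta A_i\eta$ and $x\in N_i$. Also $\rad(\eta A_i\eta)=\eta N_i\eta$. By induction the chain attached to $\eta A\eta$ is $(\eta A_i\eta)_i$, and the last step gives $\eta S\eta$.
\end{proof}

\subsection{Simple pairs}
Fix $\ell\ge1$. A \emph{flagged module} is a free $\oo_m$-module $E$ of finite rank with a chain of subspaces $0=\bar E_0\subseteq\dots\subseteq\bar E_\ell=E/pE$. It is determined up to isomorphism by the vector $w(E)\in\N_0^\ell$ of dimensions of the successive quotients. Let $R(E)$ be the algebra of endomorphisms of $E$ whose reductions preserve the chain.

A \emph{pair} is a flagged module $E$ with a functional $\lambda\in R(E)^\vee$. Two pairs are \emph{equivalent} if an isomorphism of flagged modules carries one cell to the other. In a direct sum of pairs the functional is zero on the off-diagonal blocks. A pair is \emph{simple} if its algebra $\Lambda$ is a field.

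Let $\Sim$ be the set of classes of simple pairs; it depends on $q$, $m$ and $\ell$. For $M\in\Sim$ write $\Lambda=k_M$ and $d(M)=[k_M:\F_q]$. The successive quotients of the chain are modules over the local ring $B$. So $\bar w(M)=w(M)/d(M)$ is integral.

\begin{proposition}\label{prop:KS}
Every pair is equivalent to $\bigoplus_{M\in\Sim}M^{a(M)}$ for unique multiplicities $a(M)$, and then $\Lambda=\prod_M\Mat_{a(M)}(k_M)$. There is a function $h\colon\Sim\times\Sim\to\N_0$ with the following property. If $\eta,\eta'\in S$ are equal or orthogonal idempotents, cutting out pairs with multiplicities $a$ and $a'$, then
\begin{equation}\label{eq:h}
|\eta'B\eta|\,|\eta N^0\eta'|=q^{\sum_{M,M'}a(M)a'(M')h(M,M')} .
\end{equation}
\end{proposition}

\begin{proof}
The projections of a direct sum lie in $S$. By Lemma~\ref{lem:cells}(iv), the diagonal blocks of $N$ are the ideals $N$ of the summands. Hence direct sums are well defined on classes. Conversely, if $\eta\in S$ is idempotent, then $\lambda$ vanishes on the off-diagonal blocks of $N$. So the pair is equivalent to the sum of the pairs cut out by $\eta$ and $1-\eta$.

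Decompositions into simple pairs thus correspond to complete sets of primitive orthogonal idempotents of $S$. These exist and are unique up to order and conjugation by $S^\times$. Conjugate idempotents cut out equivalent pairs. Conversely, for $M\oplus M$ the matrix units lie in $S$, so orthogonal idempotents cutting out equivalent pairs are conjugate. This proves the first assertion.

Define $q^{h(M,M')}$ to be the left hand side of \eqref{eq:h} for the two projections of $M\oplus M'$. For $M=M'$ the matrix units identify all four blocks. The general case of \eqref{eq:h} follows by decomposing $\eta$ and $\eta'$ and applying Lemma~\ref{lem:cells}(iv).
\end{proof}

\subsection{The reciprocity law}
A \emph{type} is a matrix $v$ over $\N_0$ with no zero row or column. We denote its rows by $v_i$ and its number of columns by $\ell(v)$. A type $v'$ \emph{refines} $v$ if $v$ is obtained by adding up blocks of consecutive columns of $v'$. For a function $Y$ on types put
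\[
\DD Y(v)=\sum_{v'\text{ refines }v}(-1)^{\ell(v')}\,Y(v').
\]

\begin{definition}
Let $\bfe\in\N^k$, let $v$ be a type with $k$ rows, and let $\bft=(t_{ij})_{i,j\in[k]}$. Put
\[
Y_\bfe(v;\bft)=\sum_{m\ge1}T^m\sum_{M_1,\dots,M_k}\ \prod_id(M_i)\ \prod_{i,j}t_{ij}^{\,e_ie_jh(M_i,M_j)/(d(M_i)d(M_j))},
\]
where $M_i$ runs over the classes in $\Sim$ with $d(M_i)\mid e_i$ and $\bar w(M_i)=v_i$.
\end{definition}

\begin{theorem}\label{thm:Y}
The series $Y_\bfe(v;\bft)$ is admissible, and
\[
\bigl(q^{|\bfe|}\,Y_\bfe(v;\bft)\bigr)^\dagger=(-1)^k\,\DD Y_\bfe(v;\bft).
\]
\end{theorem}

The proof is given in Section~\ref{sec:quiver}. The series $Y_\bfe$ enter through sums of the following kind. Let $\kappa(e,b,r)$ be a function of $e,r\in\N$ and $b\in\N_0^k\setminus\{0\}$ with values in a $\Q$-algebra. With $z=(z_1,\dots,z_k)$, set
\begin{equation}\label{eq:W}
W_M(z)=\exp\Bigl(d(M)\sum_{e:\ d(M)\mid e}\ \sum_b\kappa(e,b,|\bar w(M)|)\,z^{eb/d(M)}\Bigr).
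\end{equation}
For a type $w$ with $k$ rows, define
\[
\Xi_\kappa(w)=\sum_{m\ge1}T^m\sum_a\ \prod_M[z^{a(M)}]W_M\ \prod_{i,j}t_{ij}^{\,\sum_{M,M'}a_i(M)a_j(M')h(M,M')},
\]
where $a\colon\Sim\to\N_0^k$ runs over the functions with $\sum_Ma_i(M)w(M)=w_i$ for all $i$.

\begin{lemma}\label{lem:exp}
We have
\begin{equation}\label{eq:exp}
\Xi_\kappa(w)=\sum_{r\ge1}\frac1{r!}\sum_{\bfe',b,v'}\ \prod_{j=1}^r\kappa(e'_j,b_j,|v'_j|)\ Y_{\bfe'}(v';\bft^b).
\end{equation}
Here $\bfe'\in\N^r$, the $b_1,\dots,b_r$ lie in $\N_0^k\setminus\{0\}$, and $v'$ is a type with $r$ rows such that $\sum_je'_jb_{ji}v'_j=w_i$ for all $i$. The entries of $\bft^b$ are $(\bft^b)_{jl}=\prod_{i,i'}t_{ii'}^{b_{ji}b_{li'}}$. The same formula holds with $\DD\Xi_\kappa$ and $\DD Y_{\bfe'}$ in place of $\Xi_\kappa$ and $Y_{\bfe'}$.
\end{lemma}

\begin{proof}
Give each $M$ its own variables, write $\prod_MW_M$ as a single exponential, and expand. This yields \eqref{eq:exp}. For fixed $\bfe'$ and $b$, the map $v'\mapsto w$ acts linearly on columns and sends non-zero columns to non-zero columns. So a type whose image refines $w$ is a refinement of exactly one type with image $w$. Refinement preserves row sums, and the last assertion follows.
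\end{proof}

\section{Irreducible characters}\label{sec:char}

In this section we deduce the main results from Theorem~\ref{thm:Y}. Let $E$ be a flagged module of rank $n$, put $R=R(E)$, and assume that $p>2n+2$. A character $\theta$ of $\F_q^\times$ gives a character $\theta\circ\det$ of $R^\times$. It is trivial on every group $1+N$, so it also gives a character of $\Lambda^\times$.

\begin{proposition}\label{prop:Cl}
There is a bijection between $\Irr(R^\times)$ and the disjoint union of the sets $\Irr(\Lambda^\times)$, taken over the classes of pairs $(E,\lambda)$. It commutes with twisting by the characters $\theta\circ\det$. If $\chi$ corresponds to $\rho$, then
\[
\frac{|R^\times|}{\chi(1)}=\bigl(|B|\,|N^0|\bigr)^{1/2}\cdot|\Lambda|^{-1/2}\,\frac{|\Lambda^\times|}{\rho(1)} .
\]
\end{proposition}

\begin{proof}
Let $L\subseteq\Mat_n(\oo)$ be the preimage of one of the ideals $N_i$. Then $L^n\subseteq p\Mat_n(\oo)\subseteq L$. It follows that $\exp\colon L\to1+L$ is bijective. Moreover $\gamma_{2n}(1+L)\subseteq1+p^2\Mat_n(\oo)\subseteq(1+L)^p$. So $1+L$ is torsion-free and potent, and the orbit method applies; see \cite{GS} and \cite[Theorem~5.9]{AKOV2}. It states that the irreducible characters of $1+N_i$ correspond bijectively to the coadjoint orbits $\Omega\subseteq N_i^\vee$, and are given by
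\[
\exp x\mapsto|\Omega|^{-1/2}\sum_{\lambda'\in\Omega}\psi\lambda'(x).
\]
Let $\vartheta_i$ be the character attached to $\lambda|_{N_i}$. Its degree is $|N_i:N_i\cap N_i^\perp|^{1/2}$. Its inertia group in $A_i^\times$ is $(1+N_i)(A_i\cap N_i^\perp)^\times=A_{i+1}^\times$. By the character formula, the characters of $1+N_{i+1}$ above $\vartheta_i$ are those attached to the extensions of $\lambda|_{N_i}$.

Now apply the Clifford correspondence for $i=0,1,\dots$ in turn. At each step we choose an extension of $\lambda|_{N_i}$ to $N_{i+1}$, up to the stabiliser of $\lambda|_{N_i}$. The complete sequences of choices are the $R^\times$-orbits of cells. So induction identifies $\Irr(R^\times)$ with the disjoint union of the sets $\Irr(B^\times\mid\vartheta)$. Here $\vartheta$ is the $B^\times$-invariant character of $1+N$ attached to $\lambda|_N$.

The obstruction to extending $\vartheta$ to $B^\times$ lies in $H^2(\Lambda^\times,\C^\times)$. It has $p$-power order, since $\vartheta$ extends over every $p'$-subgroup of $\Lambda^\times$; see \cite[Corollary~6.28]{Is}. Now $\Lambda^\times$ has a normal subgroup of index prime to $p$ which is a product of groups $\SL_a(k_M)$. As $p\ge5$, these are perfect and have trivial Schur multiplier \cite{St}. So $\vartheta$ extends. Fix an extension $\hat\vartheta$. By Gallagher's theorem, $\Irr(B^\times\mid\vartheta)$ consists of the distinct characters $\hat\vartheta\rho$ with $\rho\in\Irr(\Lambda^\times)$. Induction commutes with twisting, and $\chi(1)=|R^\times:B^\times|\,|N:N^0|^{1/2}\rho(1)$. This gives the remaining assertions.
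\end{proof}

Let $Q$ be a prime power and $c\mid Q-1$. Put
\[
U_c(Q,z)=\sum_{a\ge0}z^a\sum_\rho\bigl(Q^{-a^2/2}|\GL_a(\F_Q)|/\rho(1)\bigr)^s,
\]
where $\rho$ runs over the irreducible characters of $\GL_a(\F_Q)$ fixed under twisting by a character of $\F_Q^\times$ of order $c$.

\begin{lemma}\label{lem:Green}
We have
\[
\log U_c(Q,z)=\sum_{e,b\ge1}\frac{Q^e-1}{e}\,K_{c,b}(Q^e)\,z^{eb}.
\]
Here $K_{c,b}(x)$ is a $\Q$-linear combination of terms $x^{js/2}g(x)^s$, with $j\in\Z$ and $g$ as in \eqref{eq:adm}. It does not depend on $Q$, and each $K_{c,b}(q^e)$ is invariant under $*$.
\end{lemma}

\begin{proof}
For a partition $\nu$ put $n(\nu)=\sum(i-1)\nu_i$ and $\mathsf h_\nu(x)=x^{-n(\nu)-|\nu|/2}\prod(x^l-1)$, where $l$ runs over the hook lengths. These add up to $n(\nu)+n(\nu')+|\nu|$. Hence $|\mathsf h_\nu(x^{-1})|=\mathsf h_{\nu'}(x)$ for $x>1$.

Let $\Theta\cong\bar\F_Q^\times$ be the direct limit of the character groups of the groups $\F_{Q^j}^\times$. By Green's theorem \cite{Gr}, the irreducible characters $\rho$ of the groups $\GL_a(\F_Q)$ correspond to finitely supported partition-valued functions $\omega\mapsto\nu_\omega$ on the Frobenius orbits in $\Theta$. We have $a=\sum|\omega||\nu_\omega|$ and
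\[
Q^{-a^2/2}|\GL_a(\F_Q)|/\rho(1)=\prod_\omega\mathsf h_{\nu_\omega}(Q^{|\omega|}).
\]
Twisting acts by translation on $\Theta$.

The functions we count are thus constant on the orbits of the group generated by Frobenius and the subgroup $\Theta_c$ of order $c$. Let $\theta$ have period $j$ in $\Theta/\Theta_c$, and let $o$ be the order of $\theta^{Q^j-1}\in\Theta_c$. The orbit of $\theta$ consists of $c/o$ Frobenius orbits of size $jo$. It contributes to $U_c$ the factor $f_o(Q^j,z^j)$, where
\[
f_o(x,z)=\sum_\nu\mathsf h_\nu(x^o)^{sc/o}z^{c|\nu|}.
\]
For each $\xi\in\Theta_c$ there are $(Q^e-1)/c$ classes in $\Theta/\Theta_c$ with $\theta^{Q^e-1}=\xi$, and they satisfy $\theta^{Q^{el}-1}=\xi^l$. M\"obius inversion over the period gives the stated formula, with
\[
\sum_bK_{c,b}(x)z^b=\sum_{l\ge1}\frac{\mu(l)}{lc}\sum_{\xi\in\Theta_c}\log f_{\ord(\xi^l)}(x^l,z^l).
\]
Conjugation of partitions shows that the coefficients of $f_o$ are invariant under $*$.
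\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
View $J$ as a composition $w$ of $n$, that is, a type with one row. Refinements of $w$ correspond to sets $I\supseteq J$ and have $|I|+1$ columns. Let $w(E)=w$. The kernel of $\det\colon R^\times\to\F_q^\times$ is $P_{J,m}\times(1+p\oo_m)$. If $\chi\in\Irr(R^\times)$ is fixed by exactly $e$ twists, then $e\mid n$, and the restriction of $\chi$ to this kernel has $e$ distinct constituents of equal degree. Define $j_c(s)$ by $e^{2+s}=\sum_{c\mid e}j_c(s)$, and let $\delta_c\in\KK$ be the indicator function of $c\mid q-1$. Both are invariant under $*$. Then
\[
q^{m-1}\zeta_{P_{J,m}}(s)=\frac1{q-1}\sum_{c\mid n}\delta_c\,j_c(s)\sum_\chi\chi(1)^{-s},
\]
where $\chi$ runs over the characters fixed by a twist of order $c$.

For $c\mid q-1$ let $\Xi_c(w)=\sum_mT^m\sum_\chi(|R^\times|/\chi(1))^s$, with the same range for $\chi$. On the factor $\GL_{a(M)}(k_M)$ of $\Lambda^\times$, the determinant of $E/pE$ is the $|\bar w(M)|$-th power of the norm of the determinant. So the twist has order $c'=c/\gcd(c,|\bar w(M)|)$ there. By Propositions~\ref{prop:KS} and~\ref{prop:Cl}, the series $\Xi_c(w)$ is a sum $\Xi_\kappa(w)$ with $k=1$, $t_{11}=q^{s/2}$ and $W_M=U_{c'}(q^{d(M)},z)$. By Lemma~\ref{lem:Green}, these $W_M$ have the form \eqref{eq:W}, and $\kappa(e,b,r)$ is $q^e-1$ times an expression invariant under $*$.

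Theorem~\ref{thm:Y} gives, for $\bfe\in\N^r$,
\[
\Bigl(\prod_j(q^{e_j}-1)\,Y_\bfe\Bigr)^\dagger=\prod_j(1-q^{e_j})\,\bigl(q^{|\bfe|}Y_\bfe\bigr)^\dagger=\prod_j(q^{e_j}-1)\,\DD Y_\bfe .
\]
By Lemma~\ref{lem:exp}, the sum $\Xi=\sum_{c\mid n}\delta_cj_c\Xi_c$ is therefore admissible in the variable $q^{s/2}$, and $\Xi^\dagger=\DD\Xi$. Only integral powers of $q^s$ occur in its expansion, because the symplectic module $N/N^0$ has even length. So it is admissible in $q^{-s}$, with denominators of the stated form. Finally,
\[
\mathcal Z^J=\frac{|\GL_n(\F_q)|^{-s}}{x\,(q-1)}\ \Xi(w)\Big|_{T\mapsto xT},\qquad x=q^{-1-n^2s}.
\]
The operation $*$ multiplies $|\GL_n(\F_q)|^{-s}/(q-1)$ by $-x^{-1}q^{\binom n2s}$. So \eqref{eq:rules} gives $(\mathcal Z^J)^\dagger=q^{\binom n2s}\sum_{I\supseteq J}(-1)^{|I|}\mathcal Z^I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A} and Corollary~\ref{cor}]
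The group $P_J$ has finitely many irreducible characters of each degree, as its open subgroups have finite abelianisations. Hence each component $W_g$ of $(1-T)\mathcal Z^J$ is a Laurent series in $q^{-s}$ whose coefficients are polynomials in $T$. Any power of $1-T$ in its denominator therefore divides the numerator and may be cancelled. Setting $T=1$ now yields $\alpha^J$, and Theorem~\ref{thm:B} turns into \eqref{eq:A}. By \eqref{eq:IP},
\[
\Ig_n^*=q^{\binom n2s}\sum_{K\subseteq I}\alpha^IF_K\sum_{K\subseteq J\subseteq I}(-1)^{|I|+|J|}=q^{\binom n2s}\Ig_n .
\]

The index of the Iwahori subgroup is a product of cyclotomic polynomials in $q$ of total degree $\binom n2$. This gives part (i) of the corollary. For (ii), suppose that the quotient $\zeta_{\SL_n(\oo)}^*/\zeta_{\SL_n(\oo)}$ is a signed monomial. Comparing first terms shows that it equals $q^{\binom n2s}$. Then $\sum_{I\ne\varnothing}(-1)^{|I|}\alpha^I=0$. But the first term of this Dirichlet series receives contributions only from singletons $I$, and they are all negative.
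\end{proof}

\section{Moment maps and the proof of the reciprocity law}\label{sec:quiver}

Fix $\bfe\in\N^k$. Let $C_i$ be the unramified extension of $\oo_m$ of degree $e_i$, and let $C=\prod_iC_i$, with primitive idempotents $\epsilon_i$. Let $\sum c'\otimes c''$ be the separability idempotent of $C$. On any $C$-bimodule $V$, the map $\pr(x)=\sum c'xc''$ is a projection onto the centraliser $V^C$. It satisfies $\pr(x)-x\in[C,V]$ and $\pr([C,V])=0$.

Let $\gamma\in\N_0^{k\times k}$, and let $R$ be a finite algebra with a homomorphism $C\to R$. A \emph{tuple} in $R$ consists of one pair $(x,y)\in R^C\times R^C$ and, for all $i,j$, of $\gamma_{ij}$ pairs $(x,y)\in\epsilon_jR\epsilon_i\times\epsilon_iR\epsilon_j$. It is a \emph{solution} if
\begin{equation}\label{eq:mom}
\pr\Bigl(\sum[x,y]\Bigr)=0 .
\end{equation}
It is \emph{nilpotent} if the $C$-bimodule spanned by its entries is nilpotent under multiplication.

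After an unramified extension splitting $C$, tuples of endomorphisms become representations of the double of a quiver $\Gamma$, and \eqref{eq:mom} becomes the moment map equation. The vertex set of $\Gamma$ is $\coprod_i\Z/e_i$. There are $\gamma_{ij}$ arrows from each vertex of the $i$-th block to each vertex of the $j$-th block, and one further loop at every vertex. The twist is given by the rotation $\sigma\colon a\mapsto a+1$. The reflection $a\mapsto-a$ is an automorphism of $\Gamma$ which conjugates $\sigma$ to $\sigma^{-1}$.

For a type $v$ with $k$ rows, let $E=\bigoplus_iC_i\otimes E_i$, where $w(E_i)=v_i$. Put $R=R(E)$ and $A=R^C$. Define
\[
\All(v)=\sum_{m\ge1}\frac{\#\{\text{solutions in }R\}}{|A^\times|}\,T^m,
\]
and define $\Nil(v)$ in the same way using nilpotent solutions. Theorem~\ref{thm:Y} will follow from two propositions.

\begin{proposition}\label{prop:dual}
There is an admissible series in $\bft$ and $T$ which, for large $p$ and all $\gamma$, specialises to $\All(v)$ at $t_{ij}=q^{\gamma_{ij}}$. For each $\gamma$ we have $\All(v)^\dagger=\DD\Nil(v)$.
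\end{proposition}

\begin{proposition}\label{prop:expand}
There is a function $\kappa(e,b)$ with values in $\Q(q)[\bft]$, depending only on $\bfe$, with the following properties.
\begin{enumerate}
\item[(i)] Let $w$ have rows $e_iv_i$, and let $t_{ij}=q^{\gamma_{ij}}$. For $p>\sum|w_i|$ we have $\All(v)=\Xi_{q^e\kappa}(w)$ and $\Nil(v)=\Xi_{-\kappa^*}(w)$.
\item[(ii)] $\kappa(e,b)=0$ unless $e_i\mid eb_i$ for all $i$.
\item[(iii)] If $b$ is the $i$-th unit vector, then $\kappa(e_i,b)=(qt_{ii})^{e_i}/(q^{e_i}-1)$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:Y}]
Expand $\Xi_{q^e\kappa}(w)$ by \eqref{eq:exp}, and consider a non-zero term $(\bfe',b,v')$. By (ii), the numbers $n_{ji}=e'_jb_{ji}/e_i$ are integers, and $v_i=\sum_jn_{ji}v'_j$. Hence
\[
\sum_je'_j|v'_j|^2\le\sum_{i,j}e_in_{ji}|v'_j|^2\le\sum_ie_i|v_i|^2 .
\]
Equality holds throughout only if the $b_j$ are the $k$ unit vectors and $(\bfe',v')$ is the corresponding reordering of $(\bfe,v)$. By (iii), these terms add up to $Y_\bfe(v;\bft)$ times a unit of $\KK[\bft^{\pm1}]$.

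For fixed $q$, a Laurent polynomial in $\bft$ is determined by its values at $t_{ij}=q^{\gamma_{ij}}$. So $\Xi_{q^e\kappa}(w)$ is the admissible series of Proposition~\ref{prop:dual}. Induction on $\sum e_i|v_i|^2$ now shows that all series $Y_\bfe(v;\bft)$ are admissible.

By (ii), only those refinements of $w$ which come from refinements of $v$ contribute to $\DD\Xi_{-\kappa^*}(w)$. So the admissible series $\Xi_{q^e\kappa}(w)^\dagger-\DD\Xi_{-\kappa^*}(w)$ vanishes at $t_{ij}=q^{\gamma_{ij}}$ for every $\gamma$. It is therefore zero. By Lemma~\ref{lem:exp} this means that
\[
\sum_r\frac1{r!}\sum_{\bfe',b,v'}\prod_j\kappa(e'_j,b_j)^*\,\Bigl(\bigl(q^{|\bfe'|}Y_{\bfe'}\bigr)^\dagger-(-1)^r\DD Y_{\bfe'}\Bigr)(v';\bft^b)=0 .
\]
The same induction shows that every bracket vanishes.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:dual}}
Identify $A^\vee$ with the functionals $\lambda=\lambda\circ\pr$ on $R$. Detecting \eqref{eq:mom} by the characters $\psi\lambda$, we find that the number of solutions is
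\[
\sum_{\lambda\in A^\vee}|A\cap R^\perp|\prod_{i,j}\bigl(|\epsilon_jR\epsilon_i|\,|\epsilon_iR^\perp\epsilon_j|\bigr)^{\gamma_{ij}} .
\]
Write $\lambda=\tr(\xi\,\cdot)$ with $\xi\in\End_C(E)$. The number of choices of $\xi$ is a fixed power of $q$. The order over $\oo$ lifting $R$ has a basis consisting of matrix units and $p$ times matrix units, and here $p$ may be replaced by any $\varpi$ of valuation $1$. Let $\tau$ have valuation $m$. Up to additive constants, the lengths of $A\cap R^\perp$ and $\epsilon_iR^\perp\epsilon_j$ are the orders of the ideals of maximal minors of matrices $(G\mid\tau\cdot1)$, where $G$ is a Gram matrix of $\tr(\xi[\cdot,\cdot])$.

After splitting $C$, these are $\sigma$-stable ideals of $\Z[\xi,\varpi,\tau]$ which do not depend on $\gamma$. Apply \eqref{eq:Denef} to them and to $(\varpi)$ and $(\tau)$, with $\Sigma=\{\tau=0\}$. Extract the part with $\ord\varpi=1$, and substitute suitable monomials in $q$, $\bft$ and $T$ for the remaining variables. This gives $\All(v)$ up to a unit of $\KK[\bft^{\pm1}]$. Each ideal of minors contains a power of $\tau$. So each remaining $u_\kappa$ either involves $T$ or equals $q^{-\nu_\kappa}$. This proves the first assertion.

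Now fix $\gamma$, and split the flag. Let $\Gm$ act on the space of tuples in $\End(E)$, giving weight $2(b-b')+1$ to matrix entries from the $b$-th step to the $b'$-th step. This preserves \eqref{eq:mom}. The tuples in $R$ are those which reduce into $V^+$. The transposition $(x,y)\mapsto(y^{\mathrm t},x^{\mathrm t})$ and the reflection of $\Gamma$ identify the solutions counted by $n^-_{\sigma^{-1},m}$ with the solutions whose entries lie in $\rad R$.

Put $d=\sum e_i|v_i|^2$. Then $|A^\times|=q^{(m-1)d}|P|$, where $P$ is a parabolic subgroup of $\prod_i\GL_{|v_i|}(\F_{q^{e_i}})$. The order formula gives
\[
\bigl(q^d/|P|\bigr)^*=\mathrm{St}/|P|,\qquad\text{where }\ \mathrm{St}=\prod_{i,b}(-1)^{v_{ib}}q^{e_i\binom{v_{ib}}2}.
\]
So Lemma~\ref{lem:count} and \eqref{eq:rules} yield
\begin{equation}\label{eq:rad}
\All(v)^\dagger=\mathrm{St}\cdot\sum_{m\ge1}\frac{\#\{\text{solutions with entries in }\rad R\}}{|A^\times|}\,T^m .
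\end{equation}

The group $A^\times$ acts transitively on the $C$-stable refinements of the flag of any given type. Hence $\DD\Nil(v)$ counts each nilpotent solution in $R$ with weight $|A^\times|^{-1}\sum(-1)^{\ell}$. The sum runs over the $C$-stable refinements which the solution preserves, and $\ell$ is their length. By Philip Hall's theorem, this sum is the product of the M\"obius numbers of the submodule lattices of the quotients $\bar E_b/\bar E_{b-1}$. Such a number is zero unless the module is semisimple. A nilpotent tuple acts semisimply only if it acts as zero. So the product is $\mathrm{St}$ if all entries lie in $\rad R$, and it is $0$ otherwise. Thus $\DD\Nil(v)$ equals the right hand side of \eqref{eq:rad}.\qed

\subsection{Solutions over finite fields}
Let $Q=q^d$ and $K=\F_Q$, and put $D=(C/pC)\otimes_{\F_q}K$. For a finite $D$-module $U$ put $U_i=\epsilon_iU$, $a_i=\dim_KU_i$ and $\langle U\rangle=\sum\gamma_{ij}a_ia_j$. Let $G_U$ be its automorphism group. Summing over isomorphism classes, define
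\[
\mathsf A_d(z)=\sum_Uz^a\,Q^{-\langle U\rangle}\,\frac{\#\{\text{solutions in }\End_K(U)\}}{|G_U|}.
\]
Define $\mathsf N_d(z)$ in the same way using nilpotent solutions. For $\xi\in\End_D(U)$ put
\[
\omega(\xi)=|\End_{D[\xi]}(U)|\prod_{i,j}|\Hom_{K[\xi]}(U_i,U_j)|^{\gamma_{ij}} .
\]
Orthogonality of characters gives $\mathsf A_d=\sum_Uz^a|G_U|^{-1}\sum_\xi\omega(\xi)$. Let $\mathsf H_d$ be the part of this sum in which $\xi$ is nilpotent. Sorting by Jordan type shows that the coefficients of $\mathsf H_d$ are given by elements of $\Q(q)[\bft]$, evaluated at $t_{ij}=q^{\gamma_{ij}}$. The primary decomposition of $\xi$ over $K$ gives
\begin{equation}\label{eq:prim}
\mathsf A_d(z)=\prod_x\mathsf H_{d\deg x}(z^{\deg x}),
\end{equation}
where $x$ runs over the closed points of the affine line over $K$.

\begin{lemma}\label{lem:res}
In total degrees less than $p$ we have $\mathsf N_d=1/\mathsf H_d^*$.
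\end{lemma}

\begin{proof}
We fix $\gamma$ and the twist $\sigma^d$, and let $Q$ vary over the powers of $p$. Assume that $|a|<p$. For $r\ge0$ consider tuples in $\End_K(U)$ together with a scalar $c$ and $D$-linear maps $\iota\colon D^r\to U$ and $\jmath\colon U\to D^r$ such that
\[
\pr\Bigl(\sum[x,y]\Bigr)+\iota\jmath=c .
\]
Such a point is \emph{stable} if the image of $\iota$ generates $U$ under $D$ and the tuple. The automorphism group of $U$ acts freely on the stable locus. The quotient $\mathcal Q$ is a twisted family of Nakajima quiver varieties $\mathcal Q_c$ over the affine line \cite{Na}. It is smooth of relative dimension $2\delta$, where $\delta=\langle U\rangle+r|a|$, and it is projective over the affine quotient. By Lang's theorem its rational points are the $G_U$-orbits of stable rational points.

Let $\Gm$ scale all maps with weight $1$ and $c$ with weight $2$. Let $\mathcal L$ be the fibre over the origin of the affine quotient. By the Hilbert--Mumford criterion, $\mathcal L$ consists of the stable points with $c=0$, $\jmath=0$ and nilpotent tuple. Apply Lemma~\ref{lem:BB} with $V^-=0$ to $\mathcal Q$ and to $\mathcal Q_0$. This gives
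\begin{equation}\label{eq:core}
|\mathcal Q(K)|^*=Q^{-2\delta-1}|\mathcal L'(K)|,\qquad|\mathcal Q_0(K)|^*=Q^{-2\delta}|\mathcal L'(K)|,
\end{equation}
where $\mathcal L'$ carries the inverse twist. So $|\mathcal Q(K)|=Q\,|\mathcal Q_0(K)|$. Scaling $\jmath$ and the entries $y$ shows that the fibres with $c\ne0$ are isomorphic. Hence $|\mathcal Q_0(K)|=|\mathcal Q_1(K)|$.

For $c=1$ every point is stable: take traces on the quotient of $U$ by the submodule which the image of $\iota$ generates, and use $|a|<p$. With a non-trivial additive character $\psi_K$ of $K$, orthogonality now gives
\[
\sum_Uz^aQ^{-\delta}|\mathcal Q_0(K)|=\sum_U\frac{z^a}{|G_U|}\sum_\xi\psi_K(-\tr\xi)\,\omega(\xi)\,|\ker\xi|^r .
\]
The right hand side is the product of the contribution $\mathsf H_{d,r}$ of the nilpotent $\xi$ and the contribution of the invertible $\xi$. The latter does not depend on $r$. For $r=0$ the left hand side is $1$. So the right hand side equals $\mathsf H_{d,r}/\mathsf H_d$.

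The reflection of $\Gamma$ shows that $|\mathcal L'(K)|$ and $|\mathcal L(K)|$ have the same sum over all $U$ with given $a$. Thus \eqref{eq:core} yields
\[
\sum_Uz^aQ^{-\langle U\rangle-r|a|}\,|\mathcal L(K)|=\mathsf H_{d,r}^*/\mathsf H_d^* .
\]
Fix $Q$ and let $r\to\infty$. The proportion of surjective maps among the $Q^{r|a|}$ maps $\iota$ tends to $1$. So the left hand side tends to $\mathsf N_d$ coefficientwise. Each term of $\mathsf H^*_{d,r}$ with $U\ne0$ carries a factor $|\ker\xi|^{-r}\le Q^{-r}$. So $\mathsf H_{d,r}^*$ tends to $1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:expand}}
Let $\phi$ be the constant function $1$ or the indicator function of the nilpotent tuples. The number of solutions, weighted by $\phi$, is
\begin{equation}\label{eq:Fourier}
\frac1{|A|}\sum_{\lambda\in A^\vee}\ \sum_{\text{tuples in }R}\psi\lambda\Bigl(\sum[x,y]\Bigr)\,\phi .
\end{equation}
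Fix $\lambda=\lambda\circ\pr$, and form the chain $(A_i,N_i)$ of Section~\ref{sec:cells} starting from $A_0=R$. Since $C\subseteq R^\perp\subseteq S$, all its members are $C$-bimodules.

On tuples in $A_i$, the function $\phi$ is invariant under translation by tuples with entries in $N_i$. An entry which is orthogonal to all possible partners in $N_i$ is orthogonal to the whole of $N_i$, because $\lambda=\lambda\circ\pr$. So the sum over a coset of these translations vanishes unless all entries lie in $A_{i+1}$. By induction we may restrict the inner sum in \eqref{eq:Fourier} to tuples in $B=N+S$. It then equals
\[
|N^C|\,|(N^0)^C|\prod_{i,j}\bigl(|\epsilon_jN\epsilon_i|\,|\epsilon_iN^0\epsilon_j|\bigr)^{\gamma_{ij}}\sum_{\text{tuples in }\Lambda}\psi\lambda\Bigl(\sum[x,y]\Bigr)\,\phi,
\]
where tuples in $\Lambda$ are lifted to $S$.

Next sum over the members of $A^\vee$ in the cell of $\lambda$. They form a coset of $(A/N^C)^\vee$. Only tuples with $\pr\sum[x,y]\in N$ survive, and these are the solutions in $\Lambda$. For them $\pr\sum[x,y]$ lies in $[S,S]\cap N$, so the character equals $1$ by Lemma~\ref{lem:cells}(iii). The stabiliser of the cell in $A^\times$ has order $|(N^0)^C|\,|(\Lambda^C)^\times|$. Hence \eqref{eq:Fourier}, divided by $|A^\times|$, equals
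\begin{equation}\label{eq:orb}
\sum\ \prod_{i,j}\bigl(|\epsilon_jN\epsilon_i|\,|\epsilon_iN^0\epsilon_j|\bigr)^{\gamma_{ij}}\ \frac1{|(\Lambda^C)^\times|}\sum_{\text{solutions in }\Lambda}\phi .
\end{equation}
The outer sum runs over the $A^\times$-orbits of cells which meet $A^\vee$.

We describe these orbits. A cell meets $A^\vee$ exactly when $C\subseteq S$, for then $\lambda\circ\pr$ agrees with $\lambda$ on $N$. A flagged module with an action of $C$ is determined by the types of its summands $\epsilon_iE$. So an orbit amounts to a class of pairs together with an $S^\times$-conjugacy class of homomorphisms $C\to S$ giving the prescribed types. As $C$ is separable over $\oo_m$, every homomorphism $C\to\Lambda$ lifts to $S$, uniquely up to conjugation by $1+N^0$. By Proposition~\ref{prop:KS}, the orbits therefore correspond to the families $(U_M)_{M\in\Sim}$ of isomorphism classes of $(C/pC)\otimes k_M$-modules such that $a_i(M)=\dim_{k_M}\epsilon_iU_M$ satisfies $\sum_Ma_i(M)w(M)=w_i$. Here $\Lambda=\prod_M\End_{k_M}(U_M)$.

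Now use \eqref{eq:h} and $|\epsilon_jN\epsilon_i|=|\epsilon_jB\epsilon_i|/|\epsilon_j\Lambda\epsilon_i|$. The sum \eqref{eq:orb} becomes the coefficient of $T^m$ in the definition of $\Xi_\kappa(w)$, with $W_M=\mathsf A_{d(M)}$ or $W_M=\mathsf N_{d(M)}$ according to the choice of $\phi$.

It remains to bring these series into the form \eqref{eq:W}. Define $\kappa$, by recursion on $|b|$, through
\[
\log\mathsf H_d(z)=d\sum_{e:\ d\mid e}\ \sum_b\kappa(e,b)\,z^{eb/d}\qquad\text{for all }d\ge1 .
\]
By Lemma~\ref{lem:res}, $\log\mathsf N_d$ has the same form with $-\kappa^*$ in place of $\kappa$, in the degrees we need. By \eqref{eq:prim}, $\log\mathsf A_d$ has the same form with $q^e\kappa$, because the degrees of the points $x$ with $d\deg x\mid e$ add up to $q^e$. This proves (i).

Each $U_i$ is a vector space over $\F_{q^{e_i}}$. So $z^a$ occurs in $\mathsf H_d$ only if $e_i\mid da_i$ for all $i$, which gives (ii). For $d=e_i$ there are $e_i$ modules $U=U_i$ of dimension one. Each contributes $(qt_{ii})^{e_i}/(q^{e_i}-1)$ to $[z_i]\mathsf H_d$. This gives (iii).\qed

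\appendix
\section{Explicit examples}

Write $t=q^{-s}$.

\subsection{The group $\SL_2(\oo)$}
Jaikin-Zapirain's formula \cite[Theorem~7.5]{Ja} can be arranged as $\alpha^\varnothing=Z_1+Z_2+Z_3+Z_4$, where
\begin{align*}
Z_1&=\frac{q-1}2\,(q+1)^{-s}\,\frac{1-t}{1-qt},&
Z_3&=\Bigl(\frac{q^2-1}2\Bigr)^{-s}\frac{4q}{1-qt},\\
Z_2&=\frac{q+1}2\,(q-1)^{-s}\,\frac{1-t}{1-qt},&
Z_4&=1+t+(2^{1+s}-1)\bigl((q+1)^{-s}+(q-1)^{-s}\bigr).
\end{align*}
The operation $*$ multiplies $Z_1,\dots,Z_4$ by $-q^s$, $q^s$, $-q^{s-1}$ and $q^s$, respectively. So \eqref{eq:A} for $J=\varnothing$ gives $\alpha^{\{1\}}=2Z_1+(1+q^{-1})Z_3$, that is,
\[
\zeta_{P_{\{1\}}}(s)=\frac{(q-1)(1-t)+4(q+1)\bigl(\frac{q-1}2\bigr)^{-s}}{1-qt}.
\]
This changes sign under $*$, as Corollary~\ref{cor}(i) requires.

\subsection{The group $\SL_3(\oo)$}
For $I\ne\varnothing$, every degree occurring in $\alpha^I$ is divisible by $q^2+q+1$. So $g(q)=(q+1)(q-1)^2$ occurs only in $\alpha^\varnothing$. As $\deg g=3$, Theorem~\ref{thm:A} predicts that $W_g^*=W_g$. Indeed, \cite[Corollary~D]{AKOV2} gives
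\[
W_g=\frac{q^2+q+1}3\cdot\frac{1-t^3}{1-q^2t^3}-1+\frac23(1-\delta_3),
\]
where $\delta_3$ is the indicator function of $3\mid q-1$.

\end{document}
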